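\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Blow-up phenomena for the periodic Euler-Poisson system with arbitrarily small smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the one-dimensional Euler-Poisson system for electrons with pressure $\rho^\gamma/\gamma$, $\gamma\geq1$, on a circle of length $L$. Explicit resonant pairs of plasma waves which focus the acoustic characteristics are constructed. Then their stability is studied on the time scale of the focusing. As a consequence, we find initial data, arbitrarily close to the constant equilibrium in $C^\infty$, whose solutions break in finite time. This holds for every $\gamma\geq1$ when $L=4\pi\sqrt{10}/3$, and for a dense $G_\delta$ set of lengths when $\gamma\notin\{3,5,7,\dots\}$.
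\end{abstract}

\section{Introduction}
The Euler-Poisson system
\begin{equation}\label{EP}
\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\
u_t+uu_x+\rho^{\gamma-2}\rho_x=E,\\
E_x=\rho-1,
\end{array}\right.
\end{equation}
is the basic fluid model for electrons moving through a fixed background of ions. Here $\rho$ is the density, $u$ is the velocity, $E$ is the electric force and $\gamma\geq1$. Without the electric force, smooth waves of arbitrarily small amplitude break \cite{Lax}. With it, the linearization at $(\rho,u)=(1,0)$ is the Klein-Gordon equation, and steepening has to compete with dispersion.

In the whole space, dispersion prevails for small data. Small, localized, neutral and irrotational perturbations are globally smooth in dimension three \cite{Guo} and in dimension two \cite{IP,LW}. Guo, Han and Zhang \cite{GHZ} proved the same on the line for $\gamma=3$. On the other hand, singularities do form from large data \cite{WC}, and threshold conditions on the initial slopes have been studied in \cite{ELT,TW}. In particular, if the pressure is dropped from (\ref{EP}), then all data with $\rho-1$ and $u_x$ uniformly small are global \cite{ELT}.

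On a periodic domain the waves do not decay, and the known results for small data are lower bounds on the lifespan. We refer to Zheng \cite{Zheng} for the Euler-Poisson system on the two-dimensional torus. For a class of quasilinear Hamiltonian Klein-Gordon equations on the circle, Delort \cite{Delort} proved that, for almost every mass, solutions of size $\varepsilon$ live longer than any power of $1/\varepsilon$. To our knowledge, it has remained open whether all sufficiently small smooth periodic solutions of (\ref{EP}) are global.

In this paper we show that they are not. We consider (\ref{EP}) on $\mathbb T_L\triangleq\mathbb R/L\mathbb Z$ with $\int(\rho-1)dx=\int Edx=0$. For every $\gamma\geq1$ and $L=4\pi\sqrt{10}/3$, every $C^\infty$ neighborhood of $(1,0)$ contains data for which $u_x$ blows up in finite time. If $\gamma$ is not an odd integer greater than $1$, the same is true for all $L$ in a dense $G_\delta$ subset of $(0,\infty)$ (see Theorem 4.1 below).

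We work in the mass coordinate $y$. Set
$$s\triangleq\frac{\gamma+1}2,\qquad c(\eta)\triangleq(1+\eta)^{-s},\qquad P(\eta)\triangleq\int_0^\eta c(\xi)^2d\xi,$$
and consider
\begin{equation}\label{KG}
\varphi_{tt}-P(\eta)_y+\varphi=0,\qquad \eta=\varphi_y,\qquad y\in\mathbb T_L .
\end{equation}
The spatial mean of $\varphi$ is a harmonic oscillation and may be subtracted. After this, the formulas
\begin{equation}\label{Euler}
x=y+\varphi,\qquad \rho=(1+\eta)^{-1},\qquad u=\varphi_t,\qquad E=-\varphi
\end{equation}
turn a solution of (\ref{KG}) into a solution of (\ref{EP}).

Our blow-up argument shares its starting point with the scheme used by Yan, Qiao and Zhang \cite{YQZ} for a cubic Camassa-Holm system. They derive a Riccati inequality for a slope along one characteristic and bound its forcing by conservation laws. They then divide the slope by a transported density, and show that a positive reciprocal quantity is driven to zero. For (\ref{KG}) the Riccati equation is that of \cite{Lax,TW}, and with small data its forcing is far larger than its quadratic term. We therefore work with the difference between the slopes of the solution and of a two-wave background. The forcing is then bounded by almost conserved quantities (see Theorem 3.1 below), while a resonance makes the density of the characteristics grow exponentially (see Lemma 4.2 below). The use of an attracting characteristic to produce growth is known from \cite{CS} for forced linear waves and from \cite{MM} for Sobolev norms in a quasilinear Schr\"odinger equation.

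The paper has three further sections. Section 2 constructs the resonant waves. Section 3 recalls the local theory and proves the stability estimate. Section 4 gives the blow-up scenario and the blow-up result.

\section{Explicit resonant waves}
Let $k\triangleq2\pi/L$ and $\varpi_j\triangleq\sqrt{1+j^2k^2}$. For integers $\kappa=(\kappa_1,\kappa_2)$ with $\kappa_1>\kappa_2>0$, and for $n\in\mathbb Z^2$, set $|n|\triangleq|n_1|+|n_2|$ and
$$\omega^0\triangleq(\varpi_{\kappa_1},\varpi_{\kappa_2}),\quad \nu^\pm\triangleq\omega^0\mp k\kappa,\quad k_n\triangleq k\,n\cdot\kappa,\quad \Delta_n\triangleq(n\cdot\omega^0)^2-k_n^2-1.$$
A \emph{mode} is a pair $\alpha=(j,\pm)$ with $j\in\mathbb Z$, and its frequency is $\lambda_\alpha\triangleq\pm\varpi_j$. We denote by $\mathcal B$ the set of the four modes $(\kappa_i,+)$, $(-\kappa_i,-)$, and by $e_1,e_2$ the standard basis of $\mathbb Z^2$.

\begin{definition}
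The pair $(k_0,\kappa)$ is an admissible resonance of order $r$ if the following hold at $k=k_0$.

\noindent(R1) $\nu^+_2/\nu^+_1=p_1/p_2$, where $p_1,p_2$ are coprime positive integers with sum $r$. The vectors $n^+\triangleq(p_1,-p_2)$ and $n^-\triangleq(p_2,-p_1)$ satisfy $n^\pm\cdot\kappa\neq0$.

\noindent(R2) $\Delta_n\neq0$ unless $n\in\{\pm e_1,\pm e_2\}$.

\noindent(R3) If $0<|n|\leq r$ and two modes $\alpha,\alpha'$ satisfy $j-j'=n\cdot\kappa$ and $\lambda_\alpha-\lambda_{\alpha'}=n\cdot\omega^0$, then $\alpha,\alpha'\in\mathcal B$.
\end{definition}

Since $\nu_i^+\nu_i^-=1$, condition (R1) implies that $n\cdot\nu^\pm=0$ exactly when $n\in\mathbb Zn^\pm$. Thus the harmonic $n^\pm$ of the two waves travels at the sound speed $\pm1$.

\begin{lemma}\label{examples}
The following resonances are admissible.

\noindent(1) $k_0^2=9/40$ and $\kappa=(3,1)$, with $(p_1,p_2)=(2,1)$.

\noindent(2) For odd primes $\ell,d$ with $3d<\ell<d^2-2$,
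$$k_0^2=\frac{4\ell^2d^2}{(\ell^2-d^2)(\ell^2-9d^2)},\qquad\kappa=(2,1),\qquad(p_1,p_2)=\Big(\frac{\ell+d}2,\frac{\ell-d}2\Big).$$
\end{lemma}

\begin{proof}
We shall use the following fact: if $Y^2,Y'^2$ are integers and $Y-Y'$ is a nonzero integer, then $Y,Y'$ are rational, hence integers.

(1) Here $\omega^0=k_0(\frac{11}3,\frac73)$ and $\nu^+=k_0(\frac23,\frac43)$, which gives (R1). The identity $2\Delta_n=(n_1+2n_2)(2n_1+n_2)-2$ gives (R2).

For (R3), let $Y=3\lambda_\alpha/k_0$, so that $Y^2=40+9j^2$. Since $Y-Y'=11n_1+7n_2\neq0$, both numbers are integers. Hence $(j,Y)$ and $(j',Y')$ are two distinct points among $(\pm1,\pm7)$, $(\pm3,\pm11)$. Moreover, $Y-7j\equiv Y'-7j'$ modulo $10$. This residue is $0$ on $\mathcal B$ and takes the values $2,4,6,8$ at the other four points, so (R3) follows.

(2) Here
$$\omega^0=\frac{k_0}{2\ell d}(\ell^2+3d^2,\ \ell^2-3d^2),\qquad\nu^+=\frac{k_0(\ell-3d)}{2\ell d}(\ell-d,\ \ell+d),$$
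which gives (R1) with $r=\ell$. Writing $S=n_1+n_2$ and $D=n_1-n_2$, one finds
\begin{equation}\label{divisor}
\Delta_n=\frac{(S^2-1)\ell^2-(D^2-1)d^2}{\ell^2-d^2}.
\end{equation}
If $\Delta_n=0$, then $D\equiv\pm1$ modulo $\ell^2$, and $|S|\ell+|D|d$ divides $\ell^2-d^2$. Hence $|D|=|S|=1$, which is (R2).

For (R3), let $Y=2\ell d\lambda_\alpha/k_0$. Then
$$Y^2=\ell^4+9d^4+(4j^2-10)\ell^2d^2,\qquad Y-Y'=S\ell^2+3Dd^2 .$$
The last number is nonzero because $|S|,|D|\leq\ell$. So $Y$ and $Y'$ are integers, each congruent to $\pm\ell^2$ modulo $d^2$ and to $\pm3d^2$ modulo $\ell^2$. As $d^2>\ell+2$, it follows that $S,D\in\{0,\pm2\}$. Thus $n$ is a difference of two elements of $\{\pm e_1,\pm e_2\}$.

Identify a mode with the point $(jk_0,\lambda_\alpha)$ of the hyperbola $\langle\xi,\xi\rangle\triangleq\xi_2^2-\xi_1^2=1$. We have shown that $\alpha-\alpha'=\xi-\xi'\neq0$ for some $\xi,\xi'\in\mathcal B$. The points $\alpha$, $\xi$ and $-\xi'$ all lie on the line $2\langle\,\cdot\,,\xi-\xi'\rangle=\langle\xi-\xi',\xi-\xi'\rangle$. This line meets the hyperbola at most twice, and is tangent to it if $\xi=-\xi'$. Therefore $(\alpha,\alpha')$ equals $(\xi,\xi')$ or $(-\xi',-\xi)$.
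\end{proof}

Fix an admissible resonance, an integer $N>r$ and a constant $C_0$. We consider amplitudes $a=(a_1,a_2)$ and wave numbers $k$ such that
\begin{equation}\label{regime}
\varepsilon\leq a_1,a_2\leq8\varepsilon,\qquad|k-k_0|\leq C_0\varepsilon^2 .
\end{equation}
Throughout, $\varepsilon$ is small, and constants may depend on $\gamma$, the resonance, $N$ and $C_0$, but not on $\varepsilon$. For $\theta\in(\mathbb R/2\pi\mathbb Z)^2$ put $z_1\triangleq a_1e^{i\theta_1}$ and $z_2\triangleq a_2e^{-i\theta_2}$. We write $a^n\triangleq a_1^{|n_1|}a_2^{|n_2|}$.

\begin{lemma}\label{waves}
There are polynomials $\omega=\omega^0+O(\varepsilon^2)$ and $c_\pm=1+O(\varepsilon^2)$ in $a_1^2,a_2^2$, and real-valued polynomials $\bar\varphi,f_\pm$ in $z,\bar z$ which are odd in $\theta$, with the following properties. Their coefficients are smooth in $k$ near $k_0$. Put $\theta=k\kappa y-\omega t$, $\bar\eta\triangleq\bar\varphi_y$, $\bar c\triangleq c(\bar\eta)$ and
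$$\bar D_\pm\triangleq\partial_t\pm\bar c\,\partial_y,\qquad\Phi_\pm\triangleq y\mp c_\pm t+f_\pm(\theta).$$
Then $\bar\eta=2a_1\cos\theta_1+2a_2\cos\theta_2+O(\varepsilon^2)$. The residual $F\triangleq\bar\varphi_{tt}-P(\bar\eta)_y+\bar\varphi$ is a smooth function of $z$ which vanishes to order $N+1$ at $z=0$. Finally,
\begin{equation}\label{V}
V_\pm\triangleq\bar D_\pm\Phi_\pm=\pm2v_\pm a^{n^\pm}\cos(n^\pm\cdot\theta)+O(\varepsilon^{r+1}),
\end{equation}
where $v_\pm\in\mathbb R$ depend only on $s$ and the resonance. The error bounds also hold for all derivatives in $\theta$.
\end{lemma}

\begin{proof}
We look for $\bar\eta$ as a polynomial in $z,\bar z$ with real coefficients, even in $\theta$, whose Fourier coefficients at $\pm e_i$ equal $a_i$. The $y$-derivative of (\ref{KG}) reads
$$\big((n\cdot\omega)^2-k_n^2-1\big)\bar\eta_n=k_n^2\,\big(P(\bar\eta)-\bar\eta\big)_n .$$
We solve it degree by degree, up to degree $N$. For $n\neq\pm e_i$, it determines the next term of $\bar\eta_n$, by (R2). For $n=\pm e_i$, the right side is $a_i$ times a real series in $a_1^2,a_2^2$, and it determines the next term of $\omega_i$. Harmonics with $k_n=0$ are absent from $\bar\eta$ and from $P(\bar\eta)_y$. So we may put $\bar\varphi_n=\bar\eta_n/(ik_n)$ if $k_n\neq0$, and $\bar\varphi_n=0$ otherwise.

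Next,
$$\bar D_\pm\Phi_\pm=\mp(c_\pm-1)\pm(\bar c-1)(1+\partial_yf_\pm)-(\omega\mp k\kappa)\cdot\nabla_\theta f_\pm .$$
Degree by degree, up to degree $r$, we cancel the mean by the choice of $c_\pm$, and each harmonic outside $\mathbb Zn^\pm$ by the choice of $f_\pm$. Only the harmonics $n^\pm$ and $-n^\pm$ are left, and they first occur in degree $r$. Evaluating their coefficient at $k=k_0$ gives (\ref{V}).
\end{proof}

To compute $v_\pm$, we formally set $\bar z=0$, which removes all corrections to $\omega^0$. Let the subscript $ij$ denote the coefficient of $z_1^iz_2^j$, and let $n=(i,-j)$ and $k=k_0$. With $g^\pm=\partial_yf_\pm$, the construction becomes $\eta_{10}=\eta_{01}=1$ and
\begin{equation}\label{recursion}
\begin{aligned}
\eta_{ij}&=\frac{k_n^2}{\Delta_n}\big[P(\eta)-\eta\big]_{ij}&&(i+j\geq2),\\
g^\pm_{ij}&=\pm\frac{k_n}{n\cdot\nu^\pm}\big[(c(\eta)-1)(1+g^\pm)\big]_{ij}&&(1\leq i+j<r),\\
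v_\pm&=\big[(c(\eta)-1)(1+g^\pm)\big]_{ij}&&(n=n^\pm).
\end{aligned}
\end{equation}
We define the \emph{focusing rates} and the \emph{detunings} by
\begin{equation}\label{rates}
\sigma_\pm\triangleq2k_0|v_\pm\,n^\pm\cdot\kappa|\,a^{n^\pm},\qquad\sigma\triangleq\max(\sigma_+,\sigma_-),\qquad\delta_\pm\triangleq n^\pm\cdot(\pm c_\pm k\kappa-\omega).
\end{equation}
The parameters $(a,k)$ are called \emph{tuned} if, for one of the two signs,
\begin{equation}\label{tuned}
\sigma_\pm=\sigma>0\qquad\text{and}\qquad|\delta_\pm|\leq\varepsilon^{r+1}.
\end{equation}
In this case $\sigma$ is comparable to $\varepsilon^r$.

\begin{lemma}\label{cubic}
For the resonance of Lemma \ref{examples}(1), every $\gamma\geq1$ and every small $\varepsilon$, there are tuned parameters satisfying (\ref{regime}) with $k=k_0$.
\end{lemma}

\begin{proof}
The recursion (\ref{recursion}) gives
\begin{gather*}
\eta_{20}=-\tfrac{27}{10}s,\qquad\eta_{11}=\tfrac65s,\qquad\eta_{02}=-\tfrac3{10}s,\\
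\eta_{21}=-\tfrac{45}8(5s^2+s),\qquad\eta_{12}=-\tfrac9{200}(s^2+5s),\\
(g^+_{10},g^+_{01},g^+_{20},g^+_{11})=\big(-\tfrac92s,\ -\tfrac34s,\ \tfrac{693}{20}s^2+\tfrac94s,\ -\tfrac{303}{20}s^2-3s\big),\\
(g^-_{10},g^-_{01},g^-_{02},g^-_{11})=\big(\tfrac9{20}s,\ \tfrac3{10}s,\ -\tfrac3{20}(s^2+s),\ \tfrac{57}{100}s^2-\tfrac35s\big),
\end{gather*}
and then
$$v_+=\tfrac18s(41s^2-12s-8),\qquad v_-=\tfrac1{40}s(13s^2+36s-40).$$
For $s\geq1$ we have $5v_+>8v_->0$. Hence $\sigma_+/\sigma_-=5v_+a_1/(v_-a_2)>1$.

The coefficient of $z_1\bar z_2$ in $\bar\eta$ is $-\frac{72}{35}s$. Up to errors $O(\varepsilon^4)$, the proof of Lemma \ref{waves} now yields
\begin{align*}
\omega_1/k_0&=\tfrac{11}3+\tfrac{27}{22}\big[(\tfrac{37}5s^2+s)a_1^2+(\tfrac{40}7s^2+2s)a_2^2\big],\\
\omega_2/k_0&=\tfrac73+\tfrac3{14}\big[(\tfrac{40}7s^2+2s)a_1^2+(\tfrac{13}5s^2+s)a_2^2\big],\\
c_+&=1+(10s^2+s)a_1^2+(\tfrac52s^2+s)a_2^2 .
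\end{align*}
Since $\delta_+=5k_0c_+-2\omega_1+\omega_2$, we obtain
$$\delta_+/k_0=\big(\tfrac{89099}{2695}s^2+\tfrac{229}{77}s\big)a_1^2-\big(\tfrac{373}{385}s^2-\tfrac{47}{154}s\big)a_2^2+O(\varepsilon^4).$$
Take $a_1=\varepsilon$. Then $\delta_+$ is positive at $a_2=\varepsilon$ and negative at $a_2=8\varepsilon$, so it vanishes in between.
\end{proof}

The resonances of the second family have unbounded order. We show that $v_+\neq0$ by reducing it modulo $\ell$.

\begin{lemma}\label{nonzero}
Let $\gamma\geq1$ and $\gamma\notin\{3,5,7,\dots\}$. There are infinitely many primes $\ell$ such that $v_+\neq0$ for every $d$ allowed in Lemma \ref{examples}(2).
\end{lemma}

\begin{proof}
\noindent{\it Step 1}. We first regard $s$ as an indeterminate and work in $\mathbb Z_{(\ell)}[s]$, where $\mathbb Z_{(\ell)}$ is the ring of rationals with denominator prime to $\ell$. Put
$$Z=z_1+z_2,\qquad B=\binom\ell{p_1},\qquad\varkappa=2p_1-p_2=\frac{\ell+3d}2 .$$
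Then $\varkappa$ and $B/\ell$ are units. The Taylor coefficients of $c$ and $P$ of degree $l$ are $\binom{-s}l$ and $P_l=\frac1l\binom{-2s}{l-1}$. They belong to $\mathbb Z_{(\ell)}[s]$ for $l<\ell$. Those of degree $\ell$ enter $v_+$ only multiplied by $B$, which clears the factor $\ell$ from their denominators.

By (\ref{divisor}), with $S=i-j$ and $D=i+j$, the multipliers in (\ref{recursion}) satisfy the following congruences modulo $\ell^2$:
\begin{gather*}
\frac{k_n^2}{\Delta_n}\equiv\begin{cases}0,&2\leq i+j\leq\ell,\ i+j\neq\ell-1,\\[1mm] -\dfrac{\ell(2i-j)^2}{2\varkappa^2},&i+j=\ell-1,\end{cases}\\
\frac{k_n}{n\cdot\nu^+}\equiv\frac\ell\varkappa\,\frac{2i-j}{i+j},\qquad1\leq i+j<\ell .
\end{gather*}
By induction on the degree, all the coefficients which enter $v_+$ belong to $\mathbb Z_{(\ell)}[s]$, and for these coefficients we have, modulo $\ell^2$,
$$\eta\equiv Z+\eta^*,\qquad g^+\equiv\frac\ell\varkappa(2z_1-z_2)\frac{c(Z)-1}Z,$$
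where
$$\eta^*\triangleq-\frac{\ell P_{\ell-1}}{2\varkappa^2}\sum_{i+j=\ell-1}(2i-j)^2\binom{\ell-1}iz_1^iz_2^j .$$
In particular,
\begin{equation}\label{mod1}
v_+\equiv B\binom{-s}\ell\equiv-\frac{s^\ell-s}{p_1!\,p_2!}\pmod\ell .
\end{equation}

\noindent{\it Step 2}. By (\ref{mod1}), $v_+$ is a nonzero polynomial, which settles the case of transcendental $s$. Let $s$ be algebraic and irrational, and let $\ell$ be large. If $v_+(s)=0$, then the monic minimal polynomial of $s$ divides $v_+$ in $\mathbb Z_{(\ell)}[s]$. By (\ref{mod1}), it splits into linear factors modulo $\ell$. By the Frobenius density theorem, an irreducible polynomial of degree at least two fails to split modulo infinitely many primes. This settles the case.

\noindent{\it Step 3}. Let $s\geq1$ be rational. By Dirichlet's theorem, we may take $\ell$ large and congruent to $1$ modulo the denominator of $s$. We have
$$\big[(2z_1-z_2)Z^{\ell-1}\big]_{p_1p_2}=\frac{\varkappa B}\ell,\qquad[Z\eta^*]_{p_1p_2}=-\frac{BP_{\ell-1}}{2\varkappa^2}\big((\varkappa-2)^2p_1+(\varkappa+1)^2p_2\big).$$
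Also $p_1\equiv-p_2\equiv\varkappa/3$ modulo $\ell$, and the coefficient of $Z^\ell$ in $(c(Z)-1)^2$ is $\binom{-2s}\ell-2\binom{-s}\ell$. Since $c''(0)=s(s+1)$, Step 1 gives
\begin{equation}\label{mod2}
\frac{v_+}B\equiv\binom{-2s}\ell-\binom{-s}\ell+s(s+1)P_{\ell-1}\frac{3d-1}{3d}\pmod\ell .
\end{equation}
For $x\in\{s,2s\}$, let $x^\flat\in(0,1]$ be such that $x-x^\flat\in\mathbb Z$. Then $-x=(x^\flat\ell-x)-x^\flat\ell$, and $x^\flat\ell-x$ is an integer in $[0,\ell-1]$. So Lucas' theorem gives $\binom{-x}\ell\equiv-x^\flat$.

If $s\notin\mathbb Z$, then $P_{\ell-1}\equiv0$, because $2s\not\equiv1,2$ for large $\ell$. Thus $v_+/B$ is congruent to the fixed nonzero rational number $s^\flat-(2s)^\flat$. If $s=1$, then $P_{\ell-1}=-1$, and $v_+/B\equiv2(1-3d)/(3d)$, which is nonzero modulo $\ell$ because $1<3d<\ell$. The remaining integers $s$ correspond to the excluded values of $\gamma$.
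\end{proof}

\section{Local well-posedness and stability}
We use the classical local theory for uniformly hyperbolic quasilinear wave equations with smooth coefficients on the circle \cite{Kato,Majda}. Smooth data on a spacelike curve generate a unique smooth local solution. If the data are small in $H^{l+1}\times H^l$, $l\geq2$, and the source term is small, then the solution exists on any prescribed bounded time interval and obeys a linear bound in these norms. A smooth solution of (\ref{KG}) can be continued as long as $|\eta|\leq\frac12$ and its second derivatives remain bounded.

In the rest of this section we assume (\ref{regime}) and $\sigma>0$. Introduce the coordinates
$$T\triangleq\tfrac12(\Phi_--\Phi_+),\qquad X\triangleq\tfrac12(\Phi_-+\Phi_+).$$
The map $(t,y)\mapsto(T,X)$ is a diffeomorphism of $\mathbb R\times\mathbb T_L$ with differential $I+O(\varepsilon)$. Moreover, $T=c_*t+O(\varepsilon)$, where $c_*\triangleq\frac12(c_++c_-)$. Set
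$$\Omega\triangleq c_*^{-1}\big(\omega+\tfrac12(c_--c_+)k\kappa\big)=\omega^0+O(\varepsilon^2),\qquad\vartheta\triangleq k\kappa X-\Omega T .$$
Then $\vartheta-\theta$ is a linear combination of $f_+$ and $f_-$. Hence replacing $\theta$ by $\vartheta$ is a smooth change of the variable $z$ near $0$, which commutes with complex conjugation.

Let $\varphi=\bar\varphi+\psi$ solve (\ref{KG}), and put $\chi\triangleq\sqrt{\bar c}\,\psi$.

\begin{lemma}\label{hamiltonian}
As long as $\psi$ is small in $C^1$, there is a function $\Pi=\chi_T+O(\varepsilon^r|w|+|w|^2)$, where $w\triangleq(\chi,\chi_X,\Pi)$, such that
\begin{equation}\label{ham}
\chi_T=\partial_\Pi h,\qquad\Pi_T=\partial_X(\partial_{\chi_X}h)-\partial_\chi h .
\end{equation}
Here $h(T,X,w)=h_1+h_V+h_R$, with
$$h_1=\tfrac12(\Pi^2+\chi_X^2+q\chi^2),\qquad h_V=\tfrac14V_+(\chi_X-\Pi)^2-\tfrac14V_-(\chi_X+\Pi)^2 .$$
The potential is $q=1+\sum_{l=1}^r\varepsilon^lq_l(\vartheta)$, where $q_l$ is an even real trigonometric polynomial with bounded coefficients and harmonics $|n|\leq l$. The remainder vanishes at $w=0$ and satisfies
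\begin{equation}\label{hR}
|\nabla_wh_R|+|\nabla_w\partial_Th_R|\leq C(\varepsilon^{r+1}|w|+|w|^2+\varepsilon^N).
\end{equation}
\end{lemma}

\begin{proof}
The difference $\psi$ satisfies
\begin{equation}\label{psi}
\psi_{tt}-(\bar c^2\psi_y+G')_y+\psi=-F,\qquad G'\triangleq P(\bar\eta+\psi_y)-P(\bar\eta)-\bar c^2\psi_y .
\end{equation}
This is the Euler-Lagrange equation of the density
$$\big(\tfrac12\bar D_+\psi\,\bar D_-\psi-\tfrac12\psi^2-G-F\psi\big)dt\,dy,$$
where $G=O(|\psi_y|^3)$ is the primitive of $G'$ in $\psi_y$. From (\ref{V}) we get $dT\,dX=\mathcal J\,dt\,dy$ and
\begin{gather*}
\mathcal J=\bar c\,\partial_y\Phi_+\partial_y\Phi_-+\tfrac12(V_-\partial_y\Phi_+-V_+\partial_y\Phi_-),\\
\bar D_\pm=\tfrac12V_\pm(\partial_X\mp\partial_T)+\tfrac12(V_\mp\pm2\bar c\,\partial_y\Phi_\mp)(\partial_X\pm\partial_T).
\end{gather*}
Therefore, up to a quadratic form with coefficients $O(\varepsilon^{r+1})$,
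$$\mathcal J^{-1}\bar D_+\psi\,\bar D_-\psi=\bar c(\psi_T^2-\psi_X^2)-\tfrac12V_+(\psi_X-\psi_T)^2+\tfrac12V_-(\psi_X+\psi_T)^2 .$$
Modulo a divergence, $\bar c(\psi_T^2-\psi_X^2)-\mathcal J^{-1}\psi^2$ equals $\chi_T^2-\chi_X^2-\tilde q\chi^2$, where
$$\tilde q=(\bar c\mathcal J)^{-1}-\bar c^{-1/2}(\partial_T^2-\partial_X^2)\bar c^{1/2}.$$
This is a smooth function of $(a_1e^{i\vartheta_1},a_2e^{i\vartheta_2})$, even in $\vartheta$ and equal to $1$ at the origin. Let $q$ be its Taylor polynomial of degree $r$. The Legendre transform in $\chi_T$ now gives the lemma.
\end{proof}

Write $\|w\|$ for the norm of $w(T,\cdot)$ in $L^2(dX)$. Let $\chi_j,\Pi_j$ be the coefficients of $\chi,\Pi$ in the basis $L^{-1/2}e^{ijkX}$, and set $b_{(j,\pm)}\triangleq\varpi_j\chi_j\pm i\Pi_j$. Then $\sum|b_\alpha|^2=2\|w\|^2$. We denote by $b_{\mathcal B}$ the four components in $\mathcal B$. A matrix indexed by modes is called \emph{smoothing} if its entries are $O(1/\varpi_j)$ and vanish for $|j-j'|>C$.

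\begin{lemma}\label{normalform}
There is a smoothing matrix $\mathcal S(T)$ such that the quadratic form
$$Q\triangleq\tfrac14\sum_{\alpha\notin\mathcal B}\big|(b+\varepsilon\mathcal Sb)_\alpha\big|^2$$
satisfies $|dQ/dT|\leq\frac\sigma8\|w\|^2$ along the linear flow generated by $h_1$.
\end{lemma}

\begin{proof}
The linear flow has the form $ib_T=(\Lambda+\mathcal Q)b$, where $\Lambda=\mathrm{diag}(\lambda_\alpha)$ and
\begin{equation}\label{class}
\mathcal Q=\sum_{l=1}^r\varepsilon^l\sum_{|n|\leq l}e^{-in\cdot\Omega T}\mathcal Q_{l,n}.
\end{equation}
Each $\mathcal Q_{l,n}$ is a constant, real, smoothing matrix supported on $j-j'=n\cdot\kappa$. Expressions of this form are closed under products, up to $O(\varepsilon^{r+1})$ in operator norm. If $\mathcal U$ has this form, the substitution $b\mapsto(I+\mathcal U)b$ replaces $\mathcal Q$ by
$$\big(\mathcal Q+\mathcal U\mathcal Q+i\mathcal U_T+[\mathcal U,\Lambda]\big)(I+\mathcal U)^{-1}.$$
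Thus an entry of $\mathcal Q_{l,n}$ is removed, at the cost of higher order terms, by taking for $\mathcal U_{l,n}$ that entry divided by $\lambda_\alpha-\lambda_{\alpha'}-n\cdot\Omega$. Fix a large integer $J$. For $l=1,\dots,r$ in turn, we remove all entries except the following:

(a) the diagonal entries with $n=0$;

(b) the entries with $\alpha,\alpha'\in\mathcal B$;

(c) the entries with $n\in\{\pm n^+,\pm n^-\}$ and $|j|>J$.

\noindent At $k=k_0$ and $\Omega=\omega^0$, the divisors we use are nonzero, by (R3) if $n\neq0$ and trivially if $n=0$. As $j\to\pm\infty$, they tend to infinity or to one of the nonzero numbers $-n\cdot\nu^+$, $-n\cdot\nu^-$. The convergence is uniform for $k$ near $k_0$. Hence the divisors stay away from zero under (\ref{regime}), and all the substitutions have the form (\ref{class}). Let $I+\varepsilon\mathcal S$ be their product.

The entries (a) are real and the entries (b) act only inside $\mathcal B$, so neither contributes to $dQ/dT$. The entries (c) occur only in the last step $l=r$, so their size does not depend on $J$. Consequently,
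$$|dQ/dT|\leq(C\varepsilon^r/J+C_J\varepsilon^{r+1})\|w\|^2,$$
with $C$ independent of $J$. Choose first $J$ large and then $\varepsilon$ small.
\end{proof}

\begin{theorem}\label{stability}
Let $A\triangleq3r+4$ and $T_0\leq\varepsilon^{-r-1}$. If $\psi$ is smooth and $|w|\leq\varepsilon^A$ for $0\leq T\leq T_0$, then
$$\|w(T)\|\leq2\varepsilon^{-A}\big(\|w(0)\|+\varepsilon^N\big)e^{\sigma T},\qquad0\leq T\leq T_0 .$$
\end{theorem}

\begin{proof}
Put $W_0=\varepsilon^{-A}(\|w(0)\|+\varepsilon^N)$ and $W(T)=\max(W_0,\sup_{[0,T]}\|w\|)$.

\noindent{\it Step 1}. We claim that
\begin{equation}\label{block}
|b_{\mathcal B}(T)|\leq C\varepsilon W(T).
\end{equation}
Differentiate the approximate solution with respect to its phases and amplitudes. The four functions
$$Z_i=a_i^{-1}\partial_{\theta_i}\bar\varphi,\qquad Z_{i+2}=\partial_{a_i}\bar\varphi\big|_\theta-t\sum_{l=1}^2a_l(\partial_{a_i}\omega_l)Z_l,\qquad i=1,2,$$
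are $O(1+T)$ in $C^1$ and satisfy $Z_{tt}-(\bar c^2Z_y)_y+Z=O(\varepsilon^N(1+T))$. Consider the symplectic pairings
$$I_Z(T)\triangleq\int_{T=\mathrm{const}}(\psi_tZ-\psi Z_t)\,dy+\big((\bar c^2\psi_y+G')Z-\bar c^2\psi Z_y\big)\,dt .$$
By Stokes' theorem and (\ref{psi}), $|dI_Z/dT|\leq C(1+T)(\varepsilon^N+\|w\|^2)$. Since $(1+T)^3\leq8\varepsilon^{1-A}$ and $\|w\|\leq C\varepsilon^A$, it follows that $(1+T)|I_Z(T)|\leq C\varepsilon W(T)$.

On a fixed curve $T=\mathrm{const}$ we have $t=T/c_*+O(\varepsilon)$. Hence suitable combinations of the four functions, with constant coefficients of size $O(1+T)$, agree there with $\cos\vartheta_i$ and $\sin\vartheta_i$ up to $O(\varepsilon)$, together with their first derivatives. Therefore
$$\Big|\int(\Pi-i\Omega_l\chi)e^{-i\vartheta_l}dX\Big|\leq C\varepsilon W(T),\qquad l=1,2 .$$
As $\Omega=\omega^0+O(\varepsilon^2)$ and $b_{(-j,-)}=\overline{b_{(j,+)}}$, this is (\ref{block}).

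\noindent{\it Step 2}. Define
$$\mathcal K\triangleq Q-\int h_1\,dX,\qquad\mathcal E\triangleq\int h\,dX+\mathcal K .$$
The quadratic form $\mathcal K+\frac14|b_{\mathcal B}|^2$ is given by $\varepsilon$ times a smoothing matrix. So (\ref{hR}) and (\ref{block}) imply
\begin{equation}\label{equiv}
\mathcal E=\tfrac12\|w\|^2+O(\varepsilon W^2).
\end{equation}
By (\ref{ham}), $\frac d{dT}\int h\,dX=\int\partial_Th\,dX$. The same identity holds for $h_1$ along its own flow. Hence $d\mathcal E/dT$ is the sum of three terms.

The first is the derivative of $Q$ along the flow of $h_1$. By Lemma \ref{normalform}, it is at most $\frac\sigma8\|w\|^2$.

The second is $\int\partial_T(h_V+h_R)dX$. By (\ref{V}) and $n^\pm\cdot\omega=\pm k_{n^\pm}+O(\varepsilon^2)$, we have $|\partial_TV_\pm|\leq\sigma+C\varepsilon^{r+1}$. So this term is at most $\frac\sigma2\|w\|^2+C\varepsilon^{r+1}W^2$.

The third is the differential of $\mathcal K$ applied to the Hamiltonian vector field $\dot b$ of $h_V+h_R$. By (\ref{ham}) and (\ref{hR}), the sequence $\dot b_\alpha/\varpi_j$ has $\ell^2$ norm at most $C\varepsilon^rW$. The smoothing property absorbs the factor $\varpi_j$. So this term is at most $C(|b_{\mathcal B}|+\varepsilon\|w\|)\varepsilon^rW\leq C\varepsilon^{r+1}W^2$.

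Altogether, $d\mathcal E/dT\leq\frac34\sigma W^2$ for small $\varepsilon$. Together with (\ref{equiv}), this yields
$$(1-C\varepsilon)W(T)^2\leq W_0^2+\tfrac32\sigma\int_0^TW^2\,dT' ,$$
and Gronwall's inequality finishes the proof.
\end{proof}

\section{Blow-up}
For a smooth solution of (\ref{KG}), set
$$D_\pm\triangleq\partial_t\pm c(\eta)\partial_y,\qquad R_\pm\triangleq\varphi_t\mp\int_0^\eta c(\xi)d\xi,\qquad M_\pm\triangleq\sqrt c\,\partial_yR_\pm ,$$
and $\beta(\eta)\triangleq-c'/(2c^{3/2})$. Note that $\beta(0)=s/2\geq1/2$. We begin with the blow-up scenario, which is a form of the computation in \cite{Lax,TW}.

\begin{lemma}\label{scenario}
Smooth solutions of (\ref{KG}) satisfy
\begin{equation}\label{riccati}
D_\pm R_\pm=-\varphi,\qquad\pm c_y=D_\pm\log\sqrt c+\beta M_\pm,\qquad D_\pm M_\pm=-\beta M_\pm^2-\sqrt c\,\eta .
\end{equation}
Suppose that the maximal existence time $t^*$ lies in $(1,\infty)$, and that $(\varphi,\varphi_t,\varphi_y)=O(\varepsilon)$ at time $t^*-1$. Then the same bound holds on $[t^*-1,t^*)$, and
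$$\liminf_{t\to t^*}\inf_xu_x(t,x)=-\infty .$$
\end{lemma}

\begin{proof}
The first identity is (\ref{KG}). The second follows from $\partial_yR_\pm=D_\mp\eta$. Differentiating the first in $y$ and using the second gives the third.

By the first identity and $2\varphi_t=R_++R_-$, the sup norm of $(\varphi,R_+,R_-)$ grows by at most a fixed factor in unit time. So $\eta$ stays $O(\varepsilon)$, and the third identity bounds $M_\pm$ from above. By the continuation criterion, $M_++M_-$ is unbounded from below. Finally, $u_x=\rho(M_++M_-)/(2\sqrt c)$.
\end{proof}

Let $\bar R_\pm,\bar M_\pm$ be the same quantities formed from $\bar\varphi$, and put $\tilde R_\pm\triangleq R_\pm-\bar R_\pm$ and $\tilde M_\pm\triangleq M_\pm-\bar M_\pm$. The barred quantities satisfy (\ref{riccati}), with $F$ added to the first identity and $\sqrt{\bar c}\,F_y$ added to the third. Since $\partial_X=(y_X\mp ct_X)\partial_y+t_XD_\pm$, we have, whenever $|w|\leq\varepsilon$,
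\begin{equation}\label{tangent}
\partial_X\tilde R_\pm=(1+O(\varepsilon))\tilde M_\pm+O(|w|+\varepsilon^N).
\end{equation}
We parametrize the characteristics of $D_\pm$ by $T$, which is possible because $D_\pm T=1+O(\varepsilon)$.

\begin{lemma}\label{focusing}
Assume (\ref{regime}) and (\ref{tuned}). Suppose that $|w|\leq\varepsilon^A$ for $0\leq T\leq T_0$, where $T_0\leq C\varepsilon^{-r}\log(1/\varepsilon)$. Along every characteristic of either family,
\begin{equation}\label{difference}
\frac{d\tilde M}{dT}=-\tilde\beta\tilde M^2+\frac{\varrho'}\varrho\tilde M+\mathfrak e,\qquad\tilde\beta\geq\frac14,\qquad|\mathfrak e|\leq C(|w|+\varepsilon^N),
\end{equation}
where $\varrho>0$, $\varrho(0)=1$ and
\begin{equation}\label{upper}
\varrho(T)\leq2e^{2\sigma(T-T')}\varrho(T')\qquad\text{for }T'\leq T .
\end{equation}
Moreover, there is a point $X_0$, determined by the background alone, such that along the characteristic of the tuned family issuing from $(T,X)=(0,X_0)$,
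\begin{equation}\label{lower}
\varrho(T)\geq\tfrac12e^{2\sigma T}.
\end{equation}
\end{lemma}

\begin{proof}
We drop the subscript $\pm$. Subtract the Riccati equations for $M$ and $\bar M$, and note that $D-\bar D=O(|w|)\partial_y$. This gives (\ref{difference}) with
$$\varrho=\exp\Big(-2\int\beta\bar M\,dt\Big).$$
Differentiating $\bar D\Phi=V$ in $y$ and using the second identity in (\ref{riccati}), we find
$$\beta(\bar\eta)\bar M=V_y/\Phi_y-\bar D\log(\sqrt{\bar c}\,\Phi_y).$$
Since $\sqrt{\bar c}\,\Phi_y=1+O(\varepsilon)$ and $\varepsilon^{r+1}T_0=o(1)$, it follows that
\begin{equation}\label{logrho}
\log\frac{\varrho(T)}{\varrho(T')}=-2\int_{T'}^TV_y\,dT''+o(1)\qquad\text{as }\varepsilon\to0 .
\end{equation}
The bound $|V_y|\leq\sigma+C\varepsilon^{r+1}$ now gives (\ref{upper}).

For the tuned family, let $n=n^\pm$. By (\ref{V}) and (\ref{rates}), there is $\theta_*\in\{\pm\frac\pi2\}$ such that the phase
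$$\Theta\triangleq k_n\Phi+\delta t-\theta_*=n\cdot\theta-\theta_*+O(\varepsilon)$$
satisfies
$$k_nV=-\sigma\sin\Theta+O(\varepsilon^{r+1}),\qquad V_y=-\sigma\cos\Theta+O(\varepsilon^{r+1}).$$
By (\ref{tuned}), $D\Theta=k_nV+\delta+O(|w|)=-\sigma\sin\Theta+O(\varepsilon^{r+1})$. As $k_n\neq0$, the phase vanishes at some point $(0,X_0)$ of the universal cover. Along the characteristic issuing from this point, $|\Theta|\leq C\varepsilon$ for $0\leq T\leq T_0$. Hence $V_y=-\sigma+O(\varepsilon^{r+1})$ there, and (\ref{logrho}) gives (\ref{lower}).
\end{proof}

\begin{proposition}\label{main}
Fix an admissible resonance, a constant $C_0$ and an integer $m\geq1$, and let $N=3A(m+3)+2$. Let $\varepsilon$ be small enough, and let $(a,k)$ satisfy (\ref{regime}) and (\ref{tuned}). Then (\ref{EP}) has a smooth solution on $\mathbb T_{2\pi/k}$ with
$$\|(\rho-1,u)(0)\|_{C^m}\leq C\varepsilon,\qquad t^*\leq C\varepsilon^{-r}\log(1/\varepsilon).$$
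It satisfies $|\rho-1|+|u|\leq C\varepsilon$ on $[0,t^*)$, and $\liminf_{t\to t^*}\inf_xu_x=-\infty$.
\end{proposition}

\begin{proof}
\noindent{\it Step 1}. Choose $K\in k\mathbb Z$ with $\varepsilon^{-3A}\leq K\leq2\varepsilon^{-3A}$, and set
$$\mu\triangleq\varepsilon K^{-m-2},\qquad T_1\triangleq\frac2{3\sigma}\log\frac1\mu .$$
Then $\varepsilon^N\leq\mu/K$ and $T_1\leq C\varepsilon^{-r}\log(1/\varepsilon)$. On the curve $T=0$ we prescribe
$$\psi=0,\qquad\psi_t=-\frac\mu K\sin K(X-X_0).$$
These data are $O(\varepsilon)$ in $H^{m+4}\times H^{m+3}$. By the local theory applied to (\ref{psi}), $\psi$ exists for $|T|\leq2$ and is $O(\varepsilon)$ in $C^{m+2}$ there. This region contains the circle $t=0$, so (\ref{Euler}) gives smooth initial data of the required size. Their maximal existence time satisfies $t^*\geq\frac32$. The solution is smooth for
$$0\leq T\leq T_0\triangleq\min(T_1,\ c_*t^*-\tfrac14).$$
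On $T=0$ we have $\psi_y=-(t_X/y_X)\psi_t$, with $t_X=O(\varepsilon)$. Hence (\ref{tangent}) yields
\begin{equation}\label{initial}
|w(0)|\leq C\mu/K,\qquad\tilde M_\pm(0,X)=-\mu\cos K(X-X_0)+O(\varepsilon\mu).
\end{equation}

\noindent{\it Step 2}. We claim that
\begin{equation}\label{bootstrap}
\|w(T)\|_{L^\infty}\leq\varepsilon^A\mu e^{3\sigma T/2},\qquad0\leq T\leq T_0 .
\end{equation}
The inequality is strict at $T=0$. Suppose that it holds on an initial subinterval. Since $\mu e^{3\sigma T_1/2}=1$, both Theorem \ref{stability} and Lemma \ref{focusing} apply there. The former gives
\begin{equation}\label{L2}
\|w(T)\|\leq C\varepsilon^{2A}\mu e^{\sigma T}.
\end{equation}
Along every characteristic, (\ref{bootstrap}) implies
\begin{equation}\label{forcing}
\int_0^T|\mathfrak e|\,e^{-2\sigma T'}dT'\leq C\varepsilon^A\mu/\sigma\leq\varepsilon\mu .
\end{equation}
Drop the negative quadratic term in (\ref{difference}) and use (\ref{upper}), (\ref{initial}) and (\ref{forcing}). This gives $\tilde M_\pm\leq C\mu e^{2\sigma T}$. By (\ref{tangent}), also $\partial_X\tilde R_\pm\leq C\mu e^{2\sigma T}$.

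A periodic function $g$ with $g_X\leq\Gamma$ satisfies
$$\|g\|_{L^\infty}\leq C\big(\Gamma\|g\|_{L^2}^2\big)^{1/3}+C\|g\|_{L^2}.$$
Indeed, $|g|\geq\frac12\|g\|_{L^\infty}$ on an interval of length $\min(L,\|g\|_{L^\infty}/2\Gamma)$ on one side of a maximum point of $|g|$. We apply this inequality to $\tilde R_\pm$. Since $|w|\leq C(|\tilde R_+|+|\tilde R_-|+|\psi|)$ and $|\psi|\leq C\|w\|$, (\ref{L2}) yields
$$\|w(T)\|_{L^\infty}\leq C\varepsilon^{4A/3}\mu e^{4\sigma T/3}.$$
This improves (\ref{bootstrap}), and the claim follows by continuity.

\noindent{\it Step 3}. Along the characteristic in (\ref{lower}), consider the ratio $\zeta\triangleq-\tilde M/\varrho$. By (\ref{difference}) and (\ref{initial}),
$$\frac{d\zeta}{dT}\geq\frac14\varrho\zeta^2-\frac{|\mathfrak e|}\varrho,\qquad\zeta(0)=\mu(1+O(\varepsilon)).$$
In view of (\ref{lower}) and (\ref{forcing}), $\zeta\geq\mu/2$ on $[0,T_0]$. Dividing by $\zeta^2$ and integrating, we obtain
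$$0<\frac1{\zeta(T_0)}\leq\frac3\mu-\frac18\int_0^{T_0}e^{2\sigma T}dT .$$
If $T_0=T_1$, the last integral is at least $\frac12\mu^{-4/3}$, and the right side is negative. Hence $T_0=c_*t^*-\frac14<T_1$, which is the asserted bound on $t^*$. By (\ref{bootstrap}) and Step 1, $(\varphi,\varphi_t,\varphi_y)=O(\varepsilon)$ for $0\leq t\leq t^*-1$. Lemma \ref{scenario} gives the remaining assertions.
\end{proof}

We can now prove the main result. Call $L$ a \emph{breaking length} for $\gamma$ if, for every integer $m\geq2$, the system (\ref{EP}) has a smooth solution on $\mathbb T_L$ with finite maximal existence time $t^*$ such that
\begin{equation}\label{breaking}
\begin{gathered}
\|(\rho-1,u)(0)\|_{C^m}<\frac1m,\qquad\sup_{0\leq t<t^*}\|(\rho-1,u)(t)\|_{L^\infty}<\frac1m,\\
\liminf_{t\to t^*}\inf_xu_x(t,x)=-\infty .
\end{gathered}
\end{equation}

\begin{theorem}\label{theorem}
Let $\gamma\geq1$.

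\noindent(1) The number $L=4\pi\sqrt{10}/3$ is a breaking length. More precisely, for every $m$ and all small $\varepsilon$, there are smooth data at distance at most $C_m\varepsilon$ from $(1,0)$ in $C^m$ which break before the time $C_m\varepsilon^{-3}\log(1/\varepsilon)$.

\noindent(2) If $\gamma\notin\{3,5,7,\dots\}$, then the breaking lengths contain a dense $G_\delta$ subset of $(0,\infty)$.
\end{theorem}

\begin{proof}
Part (1) follows from Lemma \ref{cubic} and Proposition \ref{main}.

For part (2), let $\mathcal O_m$ be the interior of the set of lengths for which (\ref{breaking}) can be achieved. Take a resonance from Lemma \ref{examples}(2) with $v_+\neq0$, and let $a_1=a_2=\varepsilon$. Choose the sign for which $\sigma_\pm=\sigma$; this choice does not depend on $\varepsilon$ or $k$. The detuning $\delta_\pm$ is a smooth function of $(\varepsilon^2,k)$, equal to $-n^\pm\cdot\nu^\pm$ at $\varepsilon=0$. The latter has a simple zero at $k_0$, because
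$$\frac d{dk}\log\frac{\nu_2^+}{\nu_1^+}=\frac2{\sqrt{1+4k^2}}-\frac1{\sqrt{1+k^2}}>0 .$$
By the implicit function theorem, $\delta_\pm$ vanishes at some $k(\varepsilon)=k_0+O(\varepsilon^2)$. So (\ref{regime}) and (\ref{tuned}) hold for all $k$ in an open interval around $k(\varepsilon)$. Proposition \ref{main} shows that $2\pi/k(\varepsilon)\in\mathcal O_m$ for small $\varepsilon$. Hence the closure of $\mathcal O_m$ contains
$$\frac{2\pi}{k_0}=\frac\pi\xi\sqrt{(1-\xi^2)(1-9\xi^2)},\qquad\xi=\frac d\ell .$$
By Lemma \ref{nonzero} and the prime number theorem, the available ratios $d/\ell$ are dense in $(0,\frac13)$. The displayed function maps $(0,\frac13)$ continuously onto $(0,\infty)$. Thus each $\mathcal O_m$ is open and dense, and $\bigcap_{m\geq2}\mathcal O_m$ is the required set by Baire's theorem.
\end{proof}

\begin{remark}
Part (1) includes $\gamma=3$, so the absence of shocks on the line \cite{GHZ} does not carry over to the circle. Part (2) includes the isothermal case $\gamma=1$ and the exponents $\gamma=\frac75,\frac53,2$. Regarded as plane waves, our solutions are also irrotational small-data blow-up solutions on every rectangular torus one of whose sides is a breaking length.
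\end{remark}

\begin{remark}
We do not prove that every length, or almost every length, is a breaking length. The exponents $\gamma=3,5,7,\dots$ are missing from part (2) only because the right side of (\ref{mod2}) vanishes for them when $\ell$ is large.
\end{remark}

\end{document}
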